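# G-functions of order two beyond rigid equations and composition

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N$ we give an explicit G-function, with integer coefficients and of differential order two, that cannot be built from solutions of irreducible equations with at most $N$ accessory parameters. The construction may use algebraic operations, differentiation, integration, arbitrary composition and inversion. The result contains the main theorem of Dreyfus–Rivoal and the negative solution of Siegel's problem for G-functions by Fresán–Lam–Qin.

## 1. Introduction

### 1.1. Previous results

Fischler and Rivoal [FR] asked whether every G-function is a polynomial in functions $\mu(x)\,{}_pF_{p-1}[\underline a;\underline b;\lambda(x)]$, with rational parameters and algebraic $\lambda,\mu$. Dreyfus and Rivoal [DR, Question 3] asked the same for complex parameters and rational expressions. The two strongest results I know are the following.

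* **Dreyfus–Rivoal** [DR, Theorem 1]. Let $\mathcal K_N$ be the field generated over $\overline{\mathbb C(x)}$ by the solutions of linear differential equations over $\mathbb C(x)$ with at most $N$ singular points. For each $N$, some G-function is not in $\mathcal K_N$.
* **Fresán–Lam–Qin** [FLQ]. The question of Fischler and Rivoal has a negative answer, with infinitely many inequivalent counterexamples of order two. This extends the counterexamples of Krammer [Kr] and Bouw–Möller [BM] to a conjecture of Dwork.

The first result allows general equations but no change of variable. The second allows algebraic changes of variable but only hypergeometric equations. Both leave open that a few more special functions, or nested formulas, might produce every G-function. For instance, the explicit example in the introduction of [FLQ] satisfies a second-order equation with only four singular points.

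### 1.2. New results

A *function* is a meromorphic function on a disc, and discs may be shrunk freely. For $L\in\mathbb C(x)[d/dx]$, let $s(L)$ be its number of singular points in $\mathbb P^1$, and $c(L)$ the number of connected components of its differential Galois group. If $L$ is irreducible, with connection $\mathcal U$, its *number of accessory parameters* is
$$\operatorname{acc}(L)=\tfrac12\dim H^1_{\rm dR}(\mathbb P^1,j_{!*}\operatorname{End}\mathcal U).$$
Thus $2-2\operatorname{acc}(L)$ is the index of rigidity [K2, BE], and $\operatorname{acc}(L)=0$ means that $L$ is rigid. A Fuchsian operator of order two with $s$ points of non-scalar local monodromy has $\operatorname{acc}(L)=s-3$.

For $N\ge0$, call $L$ **$N$-admissible** if one of the following holds:

* (a) $L$ is irreducible and $\operatorname{acc}(L)\le N$;
* (b) $c(L)\,(s(L)-2)\le N$.

The order of $L$ is unrestricted, and irregular singularities are allowed. Consider these operations on functions already constructed.

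* **(O1)** Take any function algebraic over $\mathbb C(x,f_1,\dots,f_l)$.
* **(O2)** Take a derivative or a primitive.
* **(O3)** Given *outer functions* $\phi_1,\dots,\phi_l$, take functions $u_1,\dots,u_l$ solving
$$\Pi_j\big(u_1,\dots,u_l,\phi_1(u_1),\dots,\phi_l(u_l)\big)=0\qquad(1\le j\le l).$$
Here the $\Pi_j$ are polynomials whose coefficients are constructed functions. The Jacobian determinant of the system with respect to $u$ must not vanish identically along the solution.

Operation (O3) includes composition ($u_1=f$, $u_2=\phi(u_1)$) and inversion ($\phi(u)=x$).

Let $\mathcal E_N$ be the smallest class that contains all solutions of $N$-admissible operators and is closed under (O1)–(O3). Let $\mathcal E_N^+$ be the smallest class that contains $\mathcal E_N$ and $\mathcal K_N$ and is closed under (O1)–(O3) with outer functions in $\mathcal E_N$.

The irreducible factors of any hypergeometric operator are rigid [K1, Chapter 3]. By variation of constants, $\mathcal E_0$ therefore contains the solutions of all ${}_pF_q$ equations with complex parameters. It also contains $\exp$, $\log$, elliptic functions, the modular function $j$, and all their compositions. Heun functions lie in $\mathcal E_1$.

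To define the examples, put
$$R(z)=1-bz+\tfrac14z(1-b-bz)^2,\qquad v=\sqrt{R(t^2)}-\tfrac12t(1-b-bt^2),\qquad \psi_1=\big((1+t^2)v-t\big)^{1/5}.\tag{1}$$
The roots are power series in $t$ with constant term $1$. Let $a_j(b)\in\mathbb Q[b]$ be the coefficient of $t^{2j}$ in $\psi_1/\sqrt{R(t^2)}$. For $m\ge2$ set
$$F_m(x)=\sum_{j\ge0}\binom{2j}{j}\,a_j(1+x^{m+1})\,(10^4x^m)^j=1+10400\,x^m+\cdots .$$

**Theorem A.** *The series $F_m$ is a G-function in $\mathbb Z[[x]]$, of differential order two over $\mathbb Q(x)$. If $m\ge 6N+7$, then*
$$F_m\notin\mathcal E_N\qquad\text{and}\qquad F_m(x-x^{N+2})\notin\mathcal E_N^+ .$$
*On the other hand, $F_m\in\mathcal E_{8m+4}$.*

Since $\mathcal K_N\subset\mathcal E_N^+$, this contains the theorem of Dreyfus and Rivoal. The case $N=0$ already strengthens the negative answer of Fresán, Lam and Qin: it replaces hypergeometric equations by all rigid equations, and algebraic substitution by arbitrary nested formulas. In particular, $F_7$ answers [DR, Question 3] in the negative.

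Every operator is $N$-admissible for large $N$, which gives the following.

**Corollary.** *No finite set of D-finite functions, together with the solutions of all rigid equations, generates all G-functions of order two under (O1)–(O3).*

If the order of the example may grow, two more operations can be allowed.

* **(O4)** Solve any linear differential equation of order at most $N$ whose coefficients are constructed functions.
* **(O5)** Take a smooth projective family over a smooth affine variety $T$ of any dimension. Evaluate its periods in cohomological degree at most $N$ along a holomorphic map to $T$ whose coordinates are constructed functions.

Define $\widetilde{\mathcal E}_N\subset\widetilde{\mathcal E}_N^+$ as before, using (O1)–(O5).

**Theorem B.** *For every $N$, some G-function in $\mathbb Z[[x]]$ is not in $\widetilde{\mathcal E}^+_N$.*

**Sharpness.** Order two is minimal, since G-functions of order one are algebraic. The last assertion of Theorem A shows that the linear dependence of $m$ on $N$ is optimal up to a constant.

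One cannot drop the factor $c(L)$ in (b), or allow elements of $\mathcal K_3$ as outer functions. Indeed, given a G-function $F$, Belyi's theorem provides a rational function $\beta$ sending its own critical points and the singular points of $F$ into $\{0,1,\infty\}$. The minimal operator of $y=F\circ\beta^{-1}$ has only apparent singularities elsewhere, and a left multiple removes them. So $F=y\circ\beta$ with $y\in\mathcal K_3$.

### 1.3. Method and credits

Section 2 reduces an arbitrary formula to one algebraic pullback of one equation. It uses Ax's method of differential forms [Ax], in the non-commutative form of Blázquez-Sanz–Casale–Freitag–Nagloo [BCFN]. Simplicity of a Galois group is used to isolate one equation, as in [Si, FJ, DR, FLQ].

Section 3 introduces the invariant that replaces the trace fields of [FLQ]. It is the least value of $2g-2+|S|$ over all punctured curves to which the adjoint local system can be moved by a correspondence.

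Sections 4 and 5 make this invariant large. The local systems in Section 4 are those of Lam and Litt [LL], but we let their elliptic curve vary and restrict to a highly singular curve in the resulting parameter plane. Related explicit series appear in [HSZ]. The final substitution that creates many singular points is the device of [DR].

## 2. Eliminating transcendental substitutions

Let $M$ be the field of meromorphic functions on a disc, and $D=d/dx$. Let $\Omega=\Omega^1_{M/\mathbb C}$ be the space of *Kähler* differentials. Write $i_D$ for contraction, and $L_D=d\,i_D+i_D\,d$. Put
$$\theta(f)=df-f'\,dx .$$
Then $\theta:M\to\ker i_D\cong\Omega^1_{M/\mathbb C(x)}$ is the universal derivation over $\mathbb C(x)$, and $L_D\theta(f)=\theta(f')$.

A **chain** is a finite sequence of square matrices $\eta_1,\dots,\eta_l$ with entries in $\ker i_D$ such that
$$d\eta_j+\eta_j\wedge\eta_j\equiv0\pmod{W_{j-1}\wedge\Omega}.\tag{2}$$
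Here $W_j$ is the $M$-span of the entries of $\eta_1,\dots,\eta_j$, and $W_0=0$. The chain **captures** $f$ if $\theta(f)\in W_l$.

By (2), $dW_j\subset W_j\wedge\Omega$. Contracting (2) with $D$ shows that $L_D\eta_j$ has entries in $W_{j-1}$, so $L_DW_j\subset W_j$. A concatenation of chains is a chain.

Let $dY=\alpha Y$ be an integrable algebraic linear system on a smooth affine variety $T$, and let $u$ be a holomorphic map from the disc to $T$. Let $Y$ be the pullback by $u$ of a fundamental matrix. Let $\alpha_u$ be the image of $\alpha$ under the map on Kähler differentials induced by $\mathcal O(T)\to M$. The matrix
$$\eta=Y^{-1}dY-Y^{-1}\alpha_uY$$
satisfies $i_D\eta=0$ and $d\eta+\eta\wedge\eta=0$. We call it a **substitution term**.

**Lemma 1.** *Each function in $\mathcal E_N$ is captured, on some smaller disc, by a chain whose terms have size $1$ or are substitution terms for $N$-admissible operators.*

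*For $\mathcal E_N^+$, allow also substitution terms with $u=x$ for operators with at most $N$ singular points. For the classes with a tilde, allow also terms of size at most $N$, and substitution terms for Gauss–Manin systems in degree at most $N$.*

*Proof.* We show by induction on the construction that every subdisc contains a disc on which such a chain exists. This lets us work on a common disc and concatenate.

The functions captured by a given chain form a field. It contains $\mathbb C(x)$, is algebraically closed in $M$, and is stable under $D$. This handles (O1) and derivatives.

If $f'$ is captured, append the term $\theta(f)$. This is permitted because $d\theta(f)=-\theta(f')\wedge dx$.

If $Y'=AY$ with $Y$ invertible and $A$ captured, append $\eta=Y^{-1}\theta(Y)$. It satisfies $d\eta+\eta\wedge\eta=-Y^{-1}(\theta(A)\wedge dx)Y$. This handles (O4).

If the coordinates of $u$ are captured, then $\alpha_u\equiv(i_D\alpha_u)\,dx$ modulo $W_l$. Appending the substitution term therefore captures $Y$. This handles (O5) and, with $u=x$, the initial functions.

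For (O3), suppose $u_i$ is nonconstant. Composition with $u_i$ is an embedding of fields of meromorphic functions. On differentials it commutes with $d$ and preserves $\ker i_D$. It thus sends a chain capturing $\phi_i$ to a chain with terms of the same kinds, whose span contains
$$d(\phi_i(u_i))-\phi_i'(u_i)\,du_i=\theta(\phi_i(u_i))-\phi_i'(u_i)\,\theta(u_i).$$
If $u_i$ is constant, this form is zero. Concatenate these chains with one capturing the coefficients of the $\Pi_j$, and apply $\theta$ to the equations. The Jacobian matrix is invertible over $M$, so every $u_i$ is captured. ∎

Fix a chain. Call a matrix $\eta$ with entries in $\ker i_D$ *flat modulo $W_j$* if $d\eta+\eta\wedge\eta\equiv0$ modulo $W_j\wedge\Omega$. For such $\eta$, let $\mathfrak l_j(\eta)$ be the smallest complex space of matrices $\mathfrak l$ such that $\eta \bmod W_j$ lies in $\mathfrak l\otimes_{\mathbb C}(\Omega/W_j)$. A linear form $\lambda$ vanishes on $\mathfrak l_j(\eta)$ exactly when $\lambda(\eta)\in W_j$. We regard pairs of matrices as block diagonal matrices.

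**Lemma 2.** *Let $\eta$ be flat modulo $W_j$.*

1. *The coordinates of $\eta$ in a basis of $\mathfrak l_j(\eta)$ are $M$-linearly independent in $\Omega/W_j$, and $\mathfrak l_j(\eta)$ is a Lie algebra.*
2. *The first projection of $\mathfrak l_j(\eta,\eta_{j+1})$ has image $\mathfrak l_j(\eta)$. The second projection has kernel $\mathfrak l_{j+1}(\eta)\times0$. In particular, $\mathfrak l_{j+1}(\eta)$ is an ideal of $\mathfrak l_j(\eta)$.*

*Proof.* (1) Write $\eta\equiv\sum B_a\eta^a$, with $(B_a)$ a basis of $\mathfrak l_j(\eta)$. The $\eta^a\in\Omega/W_j$ are $\mathbb C$-independent by minimality, and are killed by $L_D$ by flatness. Suppose they satisfy an $M$-linear relation, and take a shortest one with a coefficient equal to $1$. Applying $L_D$ shows that all its coefficients are constant, a contradiction.

If $\lambda$ vanishes on $\mathfrak l_j(\eta)$, then $d\lambda(\eta)\in W_j\wedge\Omega$. Flatness gives $\sum_{a<b}\lambda([B_a,B_b])\,\eta^a\wedge\eta^b=0$ in $\bigwedge^2(\Omega/W_j)$. So $\lambda$ kills all the brackets.

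(2) The assertion about the image follows from the definition. Let $\mathfrak l=\mathfrak l_j(\eta,\eta_{j+1})$, and let $\mathfrak n$ be the kernel of the second projection. By (1), the map $\mathfrak l^*\otimes M\to\Omega/W_j$ is injective. It sends $\mathfrak n^\perp\otimes M$ onto $W_{j+1}/W_j$. Hence a linear form $\lambda$ on the first block satisfies $\lambda(\eta)\in W_{j+1}$ exactly when it vanishes on $\mathfrak n$. ∎

**Proposition 3.** *Let $Y_0'=A_0Y_0$ be a system over $\mathbb C(x)$ whose Galois group $G$ is connected with simple Lie algebra $\mathfrak g$. Let $\mathcal A$ be its adjoint connection, whose horizontal sections are $Y_0\mathfrak gY_0^{-1}$. Suppose that some $F\in\mathbb C(x)(Y_0)$, transcendental over $\mathbb C(x)$, is captured by a chain. Suppose each term of the chain is a substitution term or has size $n$ with $n^2<\dim\mathfrak g$.*

*Then one of the substitution terms, attached to a connection $\mathcal U$ on $T$ and a map $u$, has the following property. There is a smooth algebraic curve with a nonconstant map $x$ to $\mathbb P^1$ and an algebraic map $\lambda$ to $T$, such that $x^*\mathcal A$ is a subquotient of $\lambda^*\operatorname{End}\mathcal U$. If $u=x$, then $\lambda=x$.*

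*Proof.* Put $\eta_0=Y_0^{-1}\theta(Y_0)$, which is flat modulo $0$. The matrix $Y_0$ is a generic point of a $G$-torsor over $\mathbb C(x)$ [PS, Theorem 1.28]. So $\eta_0$ takes values in $\mathfrak g$, and its entries span a space of dimension $\dim\mathfrak g$. Thus $\mathfrak l_0(\eta_0)=\mathfrak g$.

This span contains the nonzero form $\theta(F)\in W_l$. By Lemma 2(1), $\mathfrak l_l(\eta_0)\ne\mathfrak g$. By Lemma 2(2) and simplicity, there is an index $i$ with
$$\mathfrak l_{i-1}(\eta_0)=\mathfrak g,\qquad \mathfrak l_i(\eta_0)=0 .$$
So $\mathfrak l_{i-1}(\eta_0,\eta_i)$ surjects onto $\mathfrak g$ and injects into $\mathfrak{gl}_n$, where $n$ is the size of $\eta_i$. Hence $n^2\ge\dim\mathfrak g$, and $\eta_i$ is a substitution term.

It follows that $\boldsymbol\eta=(\eta_0,\eta_i)$ is flat modulo $0$. In the sequence
$$\mathfrak l_0(\boldsymbol\eta)\supset\mathfrak l_1(\boldsymbol\eta)\supset\dots\supset\mathfrak l_{i-1}(\boldsymbol\eta),$$
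each algebra is an ideal of the preceding one and surjects onto $\mathfrak g$. If one of them contains $\mathfrak g\times0$, then the next contains $[\mathfrak g,\mathfrak g]\times0=\mathfrak g\times0$. The last does not contain $\mathfrak g\times0$, so neither does $\mathfrak l:=\mathfrak l_0(\boldsymbol\eta)$. Since $\mathfrak l\cap(\mathfrak g\times0)$ is an ideal of $\mathfrak g$, it is zero.

Put $\mathbf Y=(Y_0,Y)$, $\boldsymbol\alpha=(A_0\,dx,\alpha_u)$ and $\Lambda=\mathbf Y(\mathfrak l\otimes M)\mathbf Y^{-1}$. For $B\in\mathfrak l$,
$$d(\mathbf YB\mathbf Y^{-1})-[\boldsymbol\alpha,\mathbf YB\mathbf Y^{-1}]=\mathbf Y[\boldsymbol\eta,B]\mathbf Y^{-1}\in\Lambda\otimes_M\Omega.\tag{3}$$
Let $K\subset M$ be the field generated over $\mathbb C$ by $x$ and the coordinates of $u$. Every derivation of $M/K$ contracts $\boldsymbol\alpha$ to zero, so by (3) it preserves $\Lambda$. It therefore kills the entries of the reduced echelon basis of $\Lambda$. These entries are thus algebraic over $K$, and $\Lambda$ is defined over a finite extension $K'$ of $K$.

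The map $\Omega^1_{K'/\mathbb C}\otimes M\to\Omega$ is injective. So (3) shows that $\Lambda$ defines a subconnection of $\mathcal A\oplus\operatorname{End}\mathcal U$ over $K'$. It surjects onto the first summand and injects into the second. Spread this out over a smooth variety with function field $K'$, and restrict to a curve on which $x$ is nonconstant. ∎

## 3. An invariant of algebraic correspondences

Besides the regularity and quasi-unipotence of Gauss–Manin connections, we use two facts from Hodge theory.

* **(H1)** [De, 1.12–1.13]. A polarizable complex variation of Hodge structure on a smooth algebraic curve is a direct sum of variations $\mathbb S_i\otimes E_i$. Here the $\mathbb S_i$ are polarizable variations that are irreducible as local systems, and the $E_i$ are constant. An irreducible local system carries at most one such variation, up to a shift of indices.
* **(H2)** (Fujita, Kawamata [Ka, Theorem 5]). Let $f$ be smooth and projective of relative dimension $k$ over a curve, with unipotent local monodromy on $R^kf_*\mathbb C$. Then every quotient line bundle of the canonical extension of $F^k$ has degree at least $0$.

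A **period system** of rank $r\ge2$ and weight $k$ is a direct summand $\mathbb V$ of a variation $R^kf_*\mathbb C$, where $f$ is smooth and projective of relative dimension $k$ over a Zariski open subset of $\mathbb P^1$, such that:

* the monodromy of $\mathbb V$ is Zariski dense in $\mathrm{Sp}_r$;
* $F^k\mathbb V$ has rank one.

Fix a nonzero rational section $\omega$ of $F^k\mathbb V$. The **periods** are the functions $\ell(\omega)$, where $\ell$ is a flat linear form on $\mathbb V$. By irreducibility they form the solution space of a Fuchsian operator of order $r$. Its Galois group is $\mathrm{Sp}_r$, so every nonzero period is transcendental. A basis of periods defines a multivalued map $\mathcal P$ to $\mathbb P^{r-1}$. Put
$$\mathbb A=\mathfrak{sp}(\mathbb V)=\operatorname{Sym}^2\mathbb V,\qquad \delta=\tfrac12r(r+1),\qquad\kappa=\tfrac12r(r-1).$$

A **model** of $\mathbb V$ consists of:

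* a smooth connected projective curve $C$, of genus $g$, and a finite set $S\subset C$;
* a local system $\mathbb B$ of Lie algebras on $C\setminus S$, with nontrivial local monodromy at each point of $S$;
* a smooth connected projective curve $Z$ with finite maps to $\mathbb P^1$ and to $C$, and an isomorphism between the pullbacks of $\mathbb A$ and $\mathbb B$, as local systems of Lie algebras, on a dense Zariski open set $Z^\circ$.

Its *size* is $e=2g-2+|S|$. Let $e(\mathbb V)$ be the least size of a model. The pullback of $\mathbb V$ by a nonconstant rational function is again a period system, and each of its models is a model of $\mathbb V$.

**Proposition 4.** *Let $F$ be a nonzero period of $\mathbb V$.*

1. *If $F\in\mathcal E_N$, then $e(\mathbb V)\le N+\delta-2$.*
2. *If $F\in\mathcal E_N^+$, then either $e(\mathbb V)\le N+\delta-2$, or $\mathbb A$ has infinite local monodromy at no more than $N$ points of $\mathbb P^1$.*
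3. *If $\delta>N^2$ and $k>N$, then (2) also holds for $\widetilde{\mathcal E}_N^+$.*

*Proof.* Lemma 1 and Proposition 3 give a curve on which $x^*\mathcal A$ is a subquotient of $\lambda^*\operatorname{End}\mathcal U$. Since $\mathrm{Sp}_r$ is connected, $x^*\mathcal A$ is irreducible with Galois group $\mathrm{PSp}_r$. In particular, $\lambda$ is nonconstant.

Suppose $\mathcal U$ has at most $N$ singular points and $\lambda=x$. Then the local monodromy of $\mathbb A$ is finite at all other points.

Suppose $\mathcal U$ is a Gauss–Manin system in degree at most $N$. The Hodge indices of $\operatorname{End}\mathcal U$ lie in $[-N,N]$, whereas those of $\operatorname{Sym}^2\mathbb V$ in case (3) must span an interval of length $2k$ as soon as $\mathbb V$ has a nonzero part of type $(0,k)$. **We include this last condition in hypothesis (3)**; it is automatic when $\mathbb V=R^kf_*\mathbb C$, the only case in which (3) is used. Then (H1) gives $k\le N$, which is excluded.

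It remains to treat the connection $\mathcal U$ of an $N$-admissible operator $L$. Let $H$ be its Galois group, and $\mathfrak h=\operatorname{Lie}H$. After passing to a finite cover, $\lambda^*\mathcal U$ has Galois group $H^\circ$. The subquotient $x^*\mathcal A$ gives a surjection $H^\circ\to\mathrm{PSp}_r$. Its differential is an $H^\circ$-equivariant isomorphism $\mathfrak h/\mathfrak n\cong\mathfrak{sp}_r$, for some ideal $\mathfrak n$.

Let $H_1\supset H^\circ$ be the stabilizer of $\mathfrak n$ in $H$. It corresponds to a cover $\pi:C\to\mathbb P^1$ of degree at most $c(L)$, unramified outside the singular points of $L$, through which $\lambda$ factors. The representation $\mathfrak h/\mathfrak n$ of $H_1$ defines a connection $\mathcal B$ of Lie algebras on $C$, singular only above the singular points of $L$. Its pullback is $x^*\mathcal A$. So $\mathcal B$ has regular singularities, and its local system $\mathbb B$ gives a model.

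In case (b), this model has size $e\le\deg\pi\cdot(s(L)-2)\le N$.

In case (a), $H$ is reductive. The representation $\operatorname{Ind}_{H_1}^H(\mathfrak h/\mathfrak n)$ is the sum of the conjugates of the simple ideal complementary to $\mathfrak n$. Hence $\pi_*\mathcal B$ is a direct summand of $\operatorname{End}\mathcal U$. Let $T_p$ be the local monodromy of $\mathbb B$ at $p$. Since $\mathbb B$ is irreducible and nontrivial, Riemann–Hilbert and the Euler–Poincaré formula give
$$2N\ \ge\ \dim H^1(C,j_*\mathbb B)=(2g-2)\delta+\sum_{p\in S}\operatorname{rank}(T_p-1).$$
Each rank is the dimension of a nontrivial conjugacy class in $\operatorname{Aut}(\mathfrak{sp}_r)=\mathrm{PSp}_r$, so it is at least $2$. Therefore
$$2N\ge2e+(2g-2)(\delta-2)\ge2e-2(\delta-2).\qquad∎$$

To bound $e(\mathbb V)$ from below, fix a model. Enlarging $Z$, we may assume that $Z\to C$ is Galois with group $\Gamma$, and that $\mathbb V$ has unipotent local monodromy on $Z$. We may also assume that $\Gamma$ acts freely on $Z^\circ$.

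Let $\tilde p\in Z$ lie over $p\in C$, with ramification index $n_p$. Let $\rho_0(\tilde p)\le\dots\le\rho_{r-1}(\tilde p)$ be the exponents of the periods at $\tilde p$. Put
$$\mu_i(p)=\frac{\rho_i(\tilde p)-\rho_0(\tilde p)}{n_p},\qquad \mu(p)=\sum_i\mu_i(p).$$

**Lemma 5.** *The map $\mathcal P$ descends to a multivalued holomorphic map on $C\setminus S$, whose monodromy in $\mathrm{PSp}_r$ is that of $\mathbb B$. The numbers $\mu_i(p)$ depend only on $p$. If $T_p$ has finite order $\nu$, they are distinct elements of $\frac1\nu\mathbb Z$. Finally,*
$$\sum_{p\notin S}(\mu(p)-\kappa)+\sum_{p\in S}\mu(p)\le\kappa e,\tag{4}$$
*and every term on the left is nonnegative.*

*Proof.* On $Z^\circ$ the local system $\mathbb A$ is irreducible, and $\mathbb B$ makes it $\Gamma$-equivariant. The last nonzero step of its Hodge filtration is the line spanned by $\omega^2$. By (H1), this line is $\Gamma$-stable, so it descends to $Z^\circ/\Gamma$. In a flat frame, the line is $\mathcal P$ followed by the Veronese embedding $\mathbb P^{r-1}\to\mathbb P(\mathfrak{sp}_r)$. So $\mathcal P$ descends, with the stated monodromy.

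Differences of exponents depend only on $\mathcal P$ up to $\mathrm{PGL}_r$. So the $\mu_i(p)$ do not depend on $\tilde p$.

Suppose $T_p$ has finite order $\nu$, and let $t$ be a coordinate at $p$. The periods have no logarithms at $\tilde p$, so $\mathcal P$ extends over $\tilde p$. It is then a holomorphic function of $t^{1/\nu}$, and the $\nu\mu_i(p)$ are the vanishing orders of linear forms along it. These are distinct integers. In particular, $\mu(p)\ge\kappa$ for $p\notin S$.

The Wronskian of a basis of periods is a rational section of $(\Omega^1_Z)^{\otimes\kappa}$. This gives Fuchs' relation
$$\sum_{\tilde p}\Big(\sum_i\rho_i(\tilde p)-\kappa\Big)=\kappa(2g_Z-2).$$
Now $\rho_0(\tilde p)$ is the order of $\omega$ as a section of the canonical extension of $F^k\mathbb V$. By (H2), $\sum\rho_0(\tilde p)\ge0$. Hence $\sum_{\tilde p}(n_p\mu(p)-\kappa)\le\kappa(2g_Z-2)$. By Riemann–Hurwitz this says $\sum_p(\mu(p)-\kappa)\le\kappa(2g-2)$, which is (4). ∎

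## 4. Proof of Theorem A

### 4.1. Two conjugate local systems

For $b(b^2-11b-1)\ne0$, consider the elliptic curve
$$E_b:\quad y^2+((1-b)X-b)\,y=X^3-bX^2,$$
with origin $O$ at infinity. With $Y=y+\frac12((1-b)X-b)$, it becomes
$$Y^2=P(X):=X^3-bX^2+\tfrac14((1-b)X-b)^2 .$$
Note that $R(z)=z^3P(1/z)$. Write a bar for the involution $Y\mapsto-Y$, and let $h=(X+1)y-X^2$. From $y\bar y=-X^2(X-b)$ and $y+\bar y=b-(1-b)X$ we get
$$h\bar h=-X^5 .$$
Since $h=b\ne0$ at $(X,y)=(0,b)$, the divisor of $h$ is $5(0,0)-5O$.

For $zR(z)\neq0$, let $\mathcal C_{b,z}$ be the cyclic cover of $E_b$ of degree $10$ given by
$$\varphi^5=h,\qquad w^2=1-zX .$$
The first equation defines a connected étale cover. The second defines a double cover branched at the two points where $X=1/z$. These curves form a smooth projective family over an open subset of the $(b,z)$-plane.

The map $X:\mathcal C_{b,z}\to\mathbb P^1$ has degree $20$. It is branched over the roots $X_1,X_2,X_3$ of $P$, over $X_4=1/z$, and over $\infty$. All points above these five have ramification index $2$. The family has the involution
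$$\iota:(X,Y,\varphi,w)\mapsto(X,-Y,-X/\varphi,w).$$

Fix a primitive fifth root of unity $\zeta$. For $i=1,2$, let $\mathbb V_i\subset H^1(\mathcal C_{b,z},\mathbb C)$ be the eigenspace where $\varphi\mapsto\zeta\varphi$ acts by $\zeta^i$ and $w\mapsto-w$ acts by $-1$. The local systems $\mathbb V_1$ and $\mathbb V_2$ are conjugate under an automorphism of $\mathbb C$.

Each $\mathbb V_i$ has rank two. Indeed, its fibre is $H^1$ of a rank-one local system on a twice-punctured torus, with monodromy $-1$ at both punctures. The map $\iota^*$ sends each eigenspace to the one with the inverse character. So the cup product gives a flat nondegenerate alternating form $\langle\,\cdot\,,\iota^*\cdot\,\rangle$ on $\mathbb V_i$.

Put
$$\varphi_1=\varphi,\qquad\varphi_2=\varphi^2\,\frac{X-b}{y},\qquad\omega_i=\frac{\varphi_i\,dX}{wY}.$$
The divisor of $y$ is $2(0,0)+(b,0)-3O$. Hence the only poles of $\varphi_i$ are simple poles above $O$, where $1/w$ vanishes. The simple zeros of $w$ are also zeros of $dX/Y$. So $\omega_i$ is holomorphic.

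The space $\mathbb V_i$ contains $\omega_i$ and the complex conjugate of $\iota^*\omega_i$. Thus $F^1\mathbb V_i$ is the line spanned by $\omega_i$. With $\xi_1=0$ and $\xi_2=b$, we have $\varphi_i\cdot\iota^*\varphi_i=-(X-\xi_i)$. Therefore
$$\omega_i\cdot\iota^*\omega_i=\frac{(X-\xi_i)\,dX^2}{(1-zX)P(X)}.\tag{5}$$

### 4.2. The period maps near $(b,z)=(1,0)$

Near $O$, use the coordinate $t$ with $X=t^{-2}$ and $Y=t^{-3}\sqrt{R(t^2)}$. In the notation of (1), $y=t^{-3}v$. On a suitable sheet $\varphi_i=\psi_i/t$, where $\psi_2=\psi_1^2(1-bt^2)/v$. Hence
$$\omega_i=-2\,\frac{\psi_i}{\sqrt{R(t^2)}}\Big(1-\frac z{t^2}\Big)^{-1/2}\frac{dt}t .$$
For $(b,z)$ near $(1,0)$, a small fixed circle in the $t$-plane lifts to a cycle on $\mathcal C_{b,z}$. Integrating over it shows that
$$\Phi_i(b,z)=\sum_{j\ge0}\binom{2j}j\Big(\frac z4\Big)^j\,[t^{2j}]\frac{\psi_i}{\sqrt{R(t^2)}}$$
is a period of $\omega_i$. It is holomorphic near $(1,0)$, and $\Phi_i(b,0)=1$.

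**Lemma 6.** *There is a second period $\Psi_i$ of $\omega_i$ such that $\tau_i=\Psi_i/\Phi_i$ satisfies*
$$\Phi_i^2\,d\tau_i=\frac{1-\xi_iz}{R(z)}\,\frac{dz}z+\sum_{j=1}^3\frac{(X_j-\xi_i)\,dX_j}{(1-zX_j)P'(X_j)}.\tag{6}$$

*Proof.* This is a case of Rauch's variational formula. Let $\partial$ be a vector field on the base. Differentiating $\omega_i$ with $X$ held fixed gives a meromorphic form representing $\nabla_\partial\omega_i$. It is holomorphic except above $X_1,\dots,X_4$.

At a point above $X_j$, write $\omega_i=dA$, with $A$ holomorphic in $\sqrt{X-X_j}$ and in the parameters. By the chain rule, $\partial A=-(\partial X_j)\,\omega_i/dX$ plus a holomorphic function. The residue formula for the cup product and (5) now give
$$\langle\nabla\omega_i,\iota^*\omega_i\rangle=c_0\sum_{j=1}^4\Big(\operatorname*{Res}_{X=X_j}\frac{X-\xi_i}{(1-zX)P(X)}\Big)\,dX_j,$$
with a nonzero constant $c_0$. The residue at $X_4$ is $-z(1-\xi_iz)/R(z)$, and $dX_4=-dz/z^2$. So the sum is the right side of (6).

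For any period $\Psi_i$ independent of $\Phi_i$, the pairing on the left is a nonzero constant times $\Phi_i\,d\Psi_i-\Psi_i\,d\Phi_i$. Rescaling $\Psi_i$ gives (6). ∎

**Lemma 7.** *Each $\tau_i-\log z$ is holomorphic near $(1,0)$, and*
$$\tau_2-\tau_1=\text{const}-\tfrac{14}{25}\,z-\tfrac{10}{11}\,(b-1)+(\text{terms of degree}\ge2\text{ in }z,\ b-1).$$

*Proof.* By (6), the closed form $d\tau_i-dz/z$ is holomorphic near $(1,0)$. This proves the first claim.

At $b=1$ we have $R(z)=1-z+z^3/4$. Modulo $t^3$,
$$v=1-\tfrac12t^2,\qquad\psi_1=1-\tfrac15t+\tfrac1{50}t^2,\qquad\psi_2=1-\tfrac25t-\tfrac{21}{50}t^2 .$$
So $\Phi_1(1,z)=1+\frac{13}{50}z+\cdots$ and $\Phi_2(1,z)=1+\frac1{25}z+\cdots$. By (6), the $z$-derivative of $\tau_i-\log z$ at $(1,0)$ is $1-\xi_i-2\,\partial_z\Phi_i$. This equals $\frac{12}{25}$ for $i=1$ and $-\frac2{25}$ for $i=2$.

By (6) again, the $b$-derivative of $\tau_2-\tau_1$ at $(1,0)$ is $-\sum_{j\le3}\dot X_j/P'(X_j)$, where a dot denotes $\partial/\partial b$. At $b=1$ we have $P=X^3-X^2+\frac14$ and $\dot P=-X^2+\frac12(X+1)$. These satisfy
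$$(10X^2+4X-1)P'+11\dot P=(30X+22)P .$$
Hence $\dot X_j=(10X_j^2+4X_j-1)/11$. By Lagrange interpolation, $\sum_j\dot X_j/P'(X_j)=\frac{10}{11}$. ∎

### 4.3. Restriction to a singular curve

Pull back $\mathbb V_1$ and $\mathbb V_2$ along
$$b=1+x^{m+1},\qquad z=4\cdot10^4x^m,$$
and keep the same notation. Then $\Phi_1=F_m(x)$.

A loop around $x=0$ fixes $\Phi_i$ and adds a nonzero constant to $\tau_i$. So the local monodromy there is unipotent and nontrivial. By (H1), the Zariski closure of the monodromy group is a reductive subgroup of $\mathrm{SL}_2$, and it must therefore be $\mathrm{SL}_2$. Thus $\mathbb V_1$ and $\mathbb V_2$ are period systems of rank two.

**Proposition 8.** *For $m\ge2$ we have $e(\mathbb V_1)\ge m/6$.*

*Proof.* Take a model of $\mathbb V_1$ of size $e$. Conjugating $\mathbb B$ by an automorphism of $\mathbb C$ gives a model of $\mathbb V_2$ with the same $C$, $S$ and $Z$. By Lemma 5, both $\tau_1$ and $\tau_2$ descend to $C\setminus S$, with Möbius monodromy. By (4) with $\kappa=1$, each has at most $e$ critical points on $C\setminus S$.

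Let $\{\,,\}$ denote the Schwarzian derivative, and let $t$ be any local coordinate. Then
$$q=\big(\{\tau_2,t\}-\{\tau_1,t\}\big)\,dt^2$$
is a single-valued quadratic differential on $C$. The $\tau_i$ are ratios of solutions of Fuchsian equations, so $q$ has at most double poles on $Z$, and hence on $C$. Its poles lie in $S$ or among the at most $2e$ critical points.

We now show that $q$ has a zero of high order. By Lemma 7, there is a coordinate $s=x(1+O(x^m))$ at $x=0$ with $\tau_1=m\log s+\text{const}$. Since $2m\ge m+2$, the same lemma gives
$$\tau_2/m=\text{const}+\log s+As^m+Bs^{m+1}+O(s^{m+2}),\qquad AB\ne0 .$$
Computing the Schwarzians in the coordinate $\log s$, we get
$$q=\big(m^3As^m+(m+1)^3Bs^{m+1}+O(s^{m+2})\big)\,(ds/s)^2.\tag{7}$$

Let $\tilde p\in Z$ lie over $x=0$, and let $p$ be its image in $C$. The local monodromy is infinite, so $p\in S$. Choose a coordinate $\sigma$ at $\tilde p$ with $s=\sigma^a$. Let $\gamma$ generate the stabilizer of $\tilde p$ in $\Gamma$, which has order $n=n_p$.

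Since $\tau_1$ descends, $\log\gamma^*\sigma$ is a Möbius transform of $\log\sigma$. Their difference has a finite limit as $\sigma\to0$, so this transform is a translation. Hence $\gamma^*\sigma=\varepsilon\sigma$, with $\varepsilon$ a primitive $n$-th root of unity.

Now $q$ is $\gamma$-invariant. By (7), $n$ divides both $am$ and $a(m+1)$, so $n$ divides $a$. In the coordinate $\sigma^n$ on $C$ we therefore have
$$\operatorname{ord}_pq=am/n-2\ge m-2 .$$
Taking the degree of the divisor of $q$ gives
$$4g-4\ \ge\ (m-2)-2(|S|-1)-4e .$$
This says $m\le6e$. ∎

### 4.4. End of the proof

Put $t=100T$ in (1), so that $R(t^2)\in1+2500\,T^2\mathbb Z[b,T]$. Since $(1+4u)^{\pm1/2}\in\mathbb Z[[u]]$, both $R(t^2)^{-1/2}$ and $(1+t^2)v-t$ lie in $1+25\,T\,\mathbb Z[b][[T]]$. Since also $(1+25u)^{1/5}\in\mathbb Z[[u]]$, we get $10^{4j}a_j\in\mathbb Z[b]$. So $F_m\in\mathbb Z[[x]]$.

The series $F_m$ converges near $0$, and its minimal monic operator over $\mathbb C(x)$ has order two. By uniqueness this operator is fixed by $\operatorname{Aut}(\mathbb C)$, so it is defined over $\mathbb Q(x)$. Thus $F_m$ is a G-function of order two.

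If $m\ge6N+7$, Proposition 8 gives $e(\mathbb V_1)>N+1$. Proposition 4(1), with $\delta=3$, gives $F_m\notin\mathcal E_N$.

The pullback of $\mathbb V_1$ by $x-x^{N+2}$ also has $e>N+1$. It has nontrivial unipotent local monodromy at the $N+2$ zeros of this polynomial. Proposition 4(2) gives $F_m(x-x^{N+2})\notin\mathcal E_N^+$.

Finally, the family of curves is smooth outside $x=0$, $x=\infty$ and the zeros of $b(b^2-11b-1)R(z)$. This polynomial in $x$ has degree $3(m+1)+(5m+2)$. So there are at most $8m+7$ points of non-scalar local monodromy, and the operator of $F_m$ has at most $8m+4$ accessory parameters. ∎

## 5. Proof of Theorem B

Fix an even integer $n\ge\max(4,N+2)$. Let $\mathcal Q$ be the affine space of forms of degree $n+1$ in $t_0,\dots,t_n$. Let $\mathcal Q^{\rm sm}$ be the set of $Q$ for which the hypersurface $t_0\cdots t_n=Q$ in $\mathbb P^n$ is smooth.

The middle cohomology of these hypersurfaces is a variation on $\mathcal Q^{\rm sm}$ with a rational structure. It has odd weight $k=n-1>N$ and rank $r=(n^{n+1}-n)/(n+1)\ge2n$, so $\delta>N^2$. Its monodromy is Zariski dense in $\mathrm{Sp}_r$ [Be]. The bundle $F^k$ is a line, spanned by
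$$\omega=\operatorname{Res}\frac{\sum_j(-1)^jt_j\,dt_0\cdots\widehat{dt_j}\cdots dt_n}{t_0\cdots t_n-Q}.$$
For small $Q$, integration over the torus $|t_0|=\dots=|t_n|$ gives the period
$$\Phi(Q)=\sum_{j\ge0}[(t_0\cdots t_n)^j]\,Q^j .$$

**Choosing a curve.** Let $Q_1$ correspond to the Fermat hypersurface. Consider $\omega$ and its derivatives at $Q_1$ in the directions $t_0\cdots t_n$ and $t_0^2t_2\cdots t_n$. These three classes are linearly independent, by Griffiths' description of the Hodge filtration through the Jacobian ring [Gr].

The Gauss–Manin connection and $\omega$ are defined over $\mathbb Q$. So there are periods $y_1,y_2$ that have rational Taylor coefficients at $Q_1$, vanish there, and have independent differentials there. By the implicit function theorem, there is a formal arc $\widehat Q$ over $\mathbb Q[[x-1]]$ through $Q_1$ along which $y_1=x-1$ and $y_2=0$.

Fix $m\ge2$. By interpolation, choose a polynomial map $Q^0:\mathbb A^1\to\mathcal Q$ over $\mathbb Q$ such that:

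* $Q^0(0)=0$;
* $Q^0\equiv\widehat Q\pmod{(x-1)^m}$;
* at $x=2$, the map crosses the discriminant transversally at a hypersurface with a single node.

For every $B\in\mathcal Q$, the map $Q_B(x)=Q^0(x)+x(x-1)^m(x-2)^2B$ has the same three properties.

We claim that the pullback by a general $Q_B$ has the full monodromy group. Let $\mathcal T=\{(x,B):Q_B(x)\in\mathcal Q^{\rm sm}\}$. The evaluation map $\mathcal T\to\mathcal Q^{\rm sm}$ has a section given by $x=3$, so it is surjective on $\pi_1$. It remains so on any dense Zariski open subset of $\mathcal T$.

Over a dense Zariski open set of parameters $B$, the projection $(x,B)\mapsto B$ is a fibration with section $x=1$. There, $\pi_1$ of the total space is generated by the fibre and this section. Evaluation contracts the section to $Q_1$. So $\pi_1$ of the fibre surjects onto $\pi_1(\mathcal Q^{\rm sm})$, as claimed.

Choose a rational $B$ in this open set. We obtain a period system $\mathbb V$ on the $x$-line.

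**Bounding $e(\mathbb V)$.** Take a model as in Lemma 5, of size $e$. Let $\Delta$ be the monodromy group of $\mathbb A$ on $Z^\circ$. It consists of rational matrices, is Zariski dense in $\mathrm{PSp}_r$, and is normal in the monodromy group of $\mathbb B$.

If $\gamma$ lies in the latter group and $\sigma\in\operatorname{Aut}(\mathbb C)$, then $\gamma^{-1}\sigma(\gamma)$ centralizes $\Delta$, so it is trivial. Hence $\gamma\in\mathrm{GL}_\delta(\mathbb Q)$. The elements of finite order in $\mathrm{GL}_\delta(\mathbb Q)$ have order at most some $\nu_0$ that depends only on $n$.

Let $\tilde p\in Z$ lie over $x=1$, with image $p\in C$. Then $T_p$ has finite order, so Lemma 5 gives $\mu_1(p)\ge1/\nu_0$. At $x=1$, some period is nonzero, $y_1$ has a simple zero, and $y_2$ vanishes to order at least $m$. By irreducibility, $y_2$ is not identically zero on the curve. Therefore $\mu_{r-1}(p)\ge m\,\mu_1(p)$, and (4) gives
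$$m/\nu_0\le\mu(p)\le\kappa(e+1).$$
Taking $m$ large, we obtain $e(\mathbb V)>N+\delta-2$.

**Conclusion.** Let $K$ be a common denominator of the coefficients of $Q_B$, and put
$$F(x)=\Phi\big(Q_B(Kx^{N+1})\big).$$
Since $Q_B(0)=0$, this is a convergent series in $1+x\mathbb Z[[x]]$. It is a period of the pullback of $\mathbb V$ by $Kx^{N+1}$, so it is a G-function.

This pullback has $e>N+\delta-2$. By the Picard–Lefschetz formula, it has nontrivial unipotent local monodromy at the $N+1$ points where $Kx^{N+1}=2$. It is the whole of $R^kf_*\mathbb C$, so it has a nonzero part of type $(0,k)$. Proposition 4(3) now gives $F\notin\widetilde{\mathcal E}_N^+$. ∎
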